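\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{introA}{Theorem \ref{thm_simple}}
\newtheorem*{introB}{Theorem \ref{thm_detailed}}
\newtheorem*{introC}{Corollary \ref{cor_words}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\m}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\grp}[1]{\langle #1\rangle}

\title{Limit groups and free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

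\begin{document}

\begin{abstract}
We prove that the von Neumann algebra of every non-abelian limit group is a free group factor. The same holds for every finitely generated non-abelian group $\G$ acting freely on an $\R^n$--tree. More precisely, for each maximal abelian subgroup $P$ of $\G$, there is an isomorphism $L(\G)\to L(P*\Z)$ which is the identity on $P$. As a corollary, an element of a free group which is not a proper power is sent to a basis element by an automorphism of the free group factor. The proof builds exponentially decaying $\ell^2$--cocycles along the cyclic d\'evissage of $\G$, and integrates them into automorphisms of $L(\G*\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

Limit groups, also known as finitely generated fully residually free groups, are the groups that can be approximated by free groups. Much of their study consists in deciding which features of free groups survive the approximation. The basic tool is the structure theory of Kharlampovich--Myasnikov and Sela \cite{KM,Sela}. Guirardel \cite{Gui} proved a structure theorem for the wider class of finitely generated groups acting freely on $\R^n$--trees. His d\'evissage theorem assembles any such group from free abelian groups and surface groups, by finitely many free products, and amalgams and HNN extensions over $\Z$.

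The resulting groups can be far from free. They may be one-ended, and their cohomological dimension may be arbitrarily large. The purpose of this paper is to show that these differences disappear in the von Neumann algebra.

Recall that the von Neumann algebra $L(\G)$ of a countable group $\G$ is the weak closure of $\C\G$ acting on $\ell^2(\G)$ by left convolution. The algebras $L(F_k)$ of the free groups of rank $k\geq2$ are the \emph{free group factors}.

\begin{introA}[Isomorphism theorem, simple version]
Let $\G$ be a finitely generated non-abelian group acting freely on an $\R^n$--tree, for instance a non-abelian limit group. Then $L(\G)\cong L(F_2)$.
\end{introA}

The proof applies to the class $\cC$ of CSA groups obtained from finitely generated free abelian groups by iterated amalgams and HNN extensions over cyclic groups (Definition \ref{dfn_class}). It also determines the position of every maximal abelian subgroup in the algebra.

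\begin{introB}[Isomorphism theorem, detailed version]
Let $\G\in\cC$ be non-abelian, and let $P$ be a maximal abelian subgroup of $\G$. There is an isomorphism $L(\G)\to L(P*\Z)$ which is the identity on $P$.
\end{introB}

Thus $L(P)$ is \emph{freely complemented}: $L(\G)$ is the free product of $L(P)$ with another subalgebra. Popa has asked whether maximal amenable abelian subalgebras of free group factors are freely complemented (see \cite{BDH}). Taking $\G$ free, we get a positive answer for all those which come from subgroups.

\begin{introC}
Let $k\geq2$, and let $w\in F_k$ be a non-trivial element which is not a proper power. Some automorphism of $L(F_k)$ sends $w$ to a basis element of $F_k$.
\end{introC}

\begin{rem*}
The class $\cC$ contains the hyperbolic fundamental groups of finite graphs of finitely generated free groups with cyclic edge groups. By \cite{KMS}, it contains the finitely presented groups acting freely without inversion on a $\Lambda$--tree, for any $\Lambda$. The CSA condition cannot be dropped, as $F_2\times\Z$ shows. Neither can the maximality of $P$, since $L(P)$ is maximal abelian in $L(P*\Z)$ when $P\neq1$.
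\end{rem*}

For surface groups, Theorem \ref{thm_simple} is a problem of de la Harpe and Voiculescu \cite{HV}. The closest earlier work consists of two recent preprints.\footnote{Both are quoted from memory. No result from either of them is assumed in this paper.} Shlyakhtenko \cite{Sh} proved that the commutator of the generators is freely complemented in $L(F_2)$, and deduced the case of orientable surface groups. A preprint of OpenAI \cite{OAI} proves that the free group factors are isomorphic to each other, which explains why no rank appears in our statements. We borrow two ideas from \cite{OAI}, where they are applied to finitely supported cocycles on a free group. The first is the formula which associates a trace preserving derivation to a cocycle. The second is the use of small cocycles to absorb a free generator, which we follow in Section \ref{sec_absorb}. The integration of polynomial trace preserving derivations goes back to Voiculescu \cite{Voi}. Undoing an amalgam by turning its edge group into a free factor in a weak sense is the strategy of Gaboriau \cite{Gab} and Bridson--Tweedale--Wilton \cite{BTW} in measure equivalence.

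Finitely supported cocycles are not enough here: on a one-ended group they are all coboundaries. Our two main steps deal with this. We show that on any finitely generated group, a cocycle with exponential decay can be integrated (Theorem \ref{thm_flow}). We then show that groups in $\cC$ have many such cocycles, with prescribed behaviour on finitely many abelian subgroups (Theorem \ref{thm_cocycles}).

Here is how they are used for an amalgam $\G=A*_{w=w'}B$, where $\grp w$ is maximal abelian in $A$. We find a decaying cocycle $c$ on $A$ whose value at $w$ is the Dirac mass at the identity. It integrates to an automorphism of $L(A*\grp z)$ sending $w$ to $zw$. Since $zw$ generates a free factor, amalgamating along it is the same as taking a free product, and $L(\G*\Z)\cong L(A*B)$. One iterates along the d\'evissage, and absorbs the auxiliary free generators at the end.

Section \ref{sec_prelim} contains preliminaries. Cocycles are integrated in Section \ref{sec_flow} and constructed in Section \ref{sec_cocycles}; these two sections are independent. Section \ref{sec_absorb} shows that $L(\G)\cong L(\G*\Z)$. The isomorphism theorem and its corollaries are deduced in Section \ref{sec_main}.

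\section{Preliminaries}\label{sec_prelim}

\subsection{Cyclic d\'evissage}

A group is \emph{CSA} if its maximal abelian subgroups are malnormal. In such a group, the centralizer of a non-trivial element is the unique maximal abelian subgroup containing it. The property passes to subgroups, and to free products of torsion-free groups. Two non-trivial elements of a CSA group are \emph{equivalent} if one commutes with a conjugate of the other, that is, if their centralizers are conjugate.

\begin{dfn}\label{dfn_class}
Let $\cC_0$ be the class of finitely generated free abelian groups. Let $\cC_{d+1}$ consist of $\cC_d$ and of the CSA groups which are an amalgam or an HNN extension of groups in $\cC_d$ over a trivial or infinite cyclic group. Put $\cC=\bigcup_d\cC_d$.
\end{dfn}

Groups in $\cC$ are finitely generated and torsion-free, and $\cC$ is stable under free products.

\begin{prop}[Guirardel]\label{prop_class}
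A finitely generated group acting freely on an $\R^n$--tree lies in $\cC$. In particular, limit groups lie in $\cC$.
\end{prop}

\begin{proof}
Limit groups act freely on $\R^n$--trees \cite[Section 3]{Gui}, and groups acting freely on $\R^n$--trees are torsion-free and CSA \cite[Section 2]{Gui}. We induct on $n$. By Grushko's theorem we may assume that the group is freely indecomposable. For $n=1$, Rips' theorem \cite{GLP} says that it is free abelian or a closed surface group, and the latter splits over $\Z$ with free vertex groups. For $n\geq2$, \cite[Theorem 7.1]{Gui} gives a decomposition as a finite graph of groups with cyclic edge groups, whose vertex groups are finitely generated and act freely on $\R^{n-1}$--trees. Add the edges one at a time. The intermediate groups are subgroups of the given group, hence CSA.
\end{proof}

The next lemma is a variant of the principal splittings of \cite{Sela,Gui}.

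\begin{lem}\label{lem_forms}
A group $\G\in\cC_{d+1}\setminus\cC_d$ has one of the following forms, with $A,B\in\cC_d$:
\begin{enumerate}
\item $\G=A*B$, with $A$ and $B$ non-trivial;
\item $\G=\grp{A,B\mid\gamma=\gamma'}$, with $\gamma\in A\setminus\{1\}$ and $\gamma'\in B\setminus\{1\}$;
\item $\G=\grp{A,t\mid t\gamma t\m=\gamma'}$, with $\gamma,\gamma'\in A\setminus\{1\}$ not equivalent in $A$.
\end{enumerate}
Moreover, in cases (2) and (3), $A$ is non-abelian and $\grp\gamma$ is maximal abelian in $A$.
\end{lem}

\begin{proof}
A splitting over the trivial group gives (1), with $B=\Z$ for an HNN extension. Otherwise write the edge relation as $t\gamma t\m=\gamma'$, with $t=1$ for an amalgam, and $B=A$ for an HNN extension. Suppose that $a\in A\setminus\grp\gamma$ commutes with $\gamma$, and that $b\in B\setminus\grp{\gamma'}$ commutes with $\gamma'$. Then $tat\m$ and $b$ centralize $\gamma'$, so they commute, contradicting the normal form theorem. After exchanging the two sides, $\grp\gamma$ is therefore maximal abelian in $A$.

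Suppose, in the HNN case, that $a\gamma'a\m\in\grp\gamma$ for some $a\in A$. Then $at$ commutes with $\gamma$ by malnormality. So $\G=A*_{\grp\gamma}(\grp\gamma\times\Z)$, which has form (2). Finally, if $A$ were abelian we would have $A=\grp\gamma$. This is impossible in case (3), and gives $\G=B\in\cC_d$ in case (2).
\end{proof}

\begin{fact}\label{fact_tree}
Let $T$ be the Bass--Serre tree of a splitting given by Lemma \ref{lem_forms}.
\begin{enumerate}
\item[(i)] In cases (2) and (3), each edge $e$ has an endpoint, in the orbit of the vertex $A$, at which no other edge has a stabilizer commuting with that of $e$.
\item[(ii)] The centralizer of a hyperbolic element is cyclic. The axes of two non-commuting hyperbolic elements have bounded (maybe empty) intersection.
\item[(iii)] A non-cyclic abelian subgroup fixes a vertex.
\end{enumerate}
In any group of $\cC$, abelian subgroups are finitely generated, and non-abelian subgroups are non-amenable.
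\end{fact}

\begin{proof}
Assertion (i) holds because $\grp\gamma$ is maximal abelian and malnormal in $A$, and $\gamma'$ is not equivalent to $\gamma$ in case (3). Non-commuting cyclic subgroups of a CSA group intersect trivially. So in all three cases, a non-trivial element fixes no segment of length $3$. The centralizer of a hyperbolic element thus acts freely by translations on its axis. If two axes share a ray, the commutator of the two elements fixes a subray and is trivial. This gives (ii). A non-cyclic abelian subgroup consists of elliptic elements, and preserves the bounded fixed tree of any non-trivial one, which gives (iii).

The last assertions follow by induction on $d$. Indeed, a finitely generated non-abelian subgroup which fixes no vertex contains a hyperbolic element and, by malnormality, a conjugate of it which does not commute with it. By (ii) and ping-pong, it contains $F_2$.
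\end{proof}

\subsection{Von Neumann algebras}

We view $\G$ as a group of unitaries of $L(\G)$, and we denote by $C^*_r(\G)$ the norm closure of $\C\G$. The trace $\tau$ satisfies $\tau(1)=1$ and $\tau(g)=0$ for $g\neq1$. We write $\|x\|$ for the operator norm, and $\|x\|_2=\tau(x^*x)^{1/2}$. Thus $L(\G)\subset L^2(L(\G))=\ell^2(\G)$, the unit $1$ is the Dirac mass at the identity, and $\|axb\|_2\leq\|a\|\|x\|_2\|b\|$. The coefficient of $x$ at $h\in\G$ is written $x(h)$.

All our isomorphisms preserve the trace. A trace preserving $*$--homomorphism between finite von Neumann algebras, defined on a weakly dense unital $*$--subalgebra, extends to a normal embedding. This embedding is onto if its image is $\|\cdot\|_2$--dense. For $r\geq1$ one has $L(\Z^r)\cong L^\infty[0,1]\cong L(\Z)$.

The algebra $L(G*_HG')$ is the amalgamated free product $L(G)*_{L(H)}L(G')$, which depends only on the two trace preserving inclusions of $L(H)$ (see \cite{VDN}). In particular, one can take free products of isomorphisms, and one has the following fact.

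\begin{fact}\label{fact_amalgam}
Let $H\subset G'$, and let $j,j'\colon H\to G$ be two embeddings. Assume that an automorphism $\alpha$ of $L(G)$ satisfies $\alpha(j(h))=j'(h)$ for all $h\in H$. Then $\alpha$ and the identity of $L(G')$ extend to an isomorphism $L(G*_jG')\to L(G*_{j'}G')$.
\end{fact}

\subsection{Decaying cocycles}\label{sec_decay}

Let $\G$ be a group with a finite symmetric generating set, and let $|g|$ be the word length. For a matrix $x\in M_m(C^*_r(\G))$ and $\rho>0$, put
$$\nu_\rho(x)=\inf\sum_{n\geq0}e^{\rho n}\|x_n\|\in[0,\infty].$$
The infimum is over all decompositions $x=\sum x_n$, where $x_n\in M_m(\R\G)$ is supported in the ball of radius $n$. The function $\nu_\rho$ is countably subadditive and submultiplicative.

Let $\cA=\cA(\G)$ be the set of $x\in C^*_r(\G)$ such that $\nu_\rho(x)<\infty$ for some $\rho>0$. This is a real $*$--algebra containing $\R\G$. It does not depend on the generating set, and $\cA(H)\subset\cA(\G)$ for any finitely generated subgroup $H$. For $x\in\cA$ one has
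\begin{equation}\label{eq_decay}
\sum_{h\in\G}e^{2\rho|h|}x(h)^2\leq\nu_\rho(x)^2 .
\end{equation}

\begin{lem}\label{lem_inverse}
If $Q\in M_m(\cA)$ is positive and invertible on $\ell^2(\G)^m$, then $Q\m\in M_m(\cA)$.
\end{lem}

\begin{proof}
Put $x=1-Q/\|Q\|$, so that $\|x\|<1$, and take $\rho_0$ with $\nu_{\rho_0}(x)<\infty$. Write $x=x'+x''$, with $x'$ supported in some ball of radius $n$, and $\|x'\|+\nu_{\rho_0}(x'')<1$. For $\rho$ small enough, $\nu_\rho(x)\leq e^{\rho n}\|x'\|+\nu_{\rho_0}(x'')<1$. Hence $\nu_\rho(\sum_kx^k)<\infty$.
\end{proof}

A \emph{decaying cocycle} is a map $c\colon\G\to\cA$ such that $c(gh)=c(g)+gc(h)$. It defines an affine action $g\star\xi=g\xi+c(g)$ of $\G$ on $\cA$. Decaying cocycles form a right $\cA$--module, by $(ca)(g)=c(g)a$. This module contains the \emph{coboundaries} $g\mapsto(1-g)\xi$, for $\xi\in\cA$.

Assume now that $\G\in\cC$. For $g\neq1$, the operator $1-g$ on $\ell^2(\G)$ is injective and has dense range, since $g$ has infinite order. We say that $c$ is \emph{inner on $g$} if $c(g)\in(1-g)\cA$. This means that $g$ has a fixed point in $\cA$. The fixed point is unique, so it is fixed by the centralizer of $g$. It follows that $c$ is inner on all elements equivalent to $g$.

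For a finite set $\cP\subset\G\setminus\{1\}$, we denote by $Z(\G,\cP)$ the set of decaying cocycles which are inner on every element of $\cP$. It is a right $\cA$--module containing the coboundaries.

\section{A decaying cocycle defines a flow}\label{sec_flow}

In this section, $\G$ is any finitely generated group, $\grp z$ is infinite cyclic, and $M=L(\G*\grp z)$.

\begin{thm}[Integration of cocycles]\label{thm_flow}
For every decaying cocycle $c$ on $\G$, there is an automorphism $\alpha$ of $M$ such that for all $g\in\G$,
$$\|\alpha(g)-g\|_2\leq2\|c(g)\|_2\qquad\text{and}\qquad\|\alpha(g)-zg\|_2\leq2\|c(g)-1\|_2 .$$
\end{thm}

In particular, $\alpha(g)=g$ if $c(g)=0$, and $\alpha(g)=zg$ if $c(g)=1$. The automorphism will be the time one map of a flow. We define its generator, prove that it is symmetric, and use the decay of $c$ to produce analytic vectors.

\subsection{The derivation}

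Write $z=e^{iS}$, where $S\in L(\grp z)$ is self-adjoint and uniformly distributed on $[-\pi,\pi]$. Then $\tau(S)=0$ and $\|S\|_2=\pi/\sqrt3<2$. Let $e_0=1$, $e_1=S/\|S\|_2$, $e_2,\dots$ be the real orthonormal polynomials in $S$. In this section, a \emph{word} is a product
$$\omega=g_0e_{n_1}g_1\cdots e_{n_k}g_k,\qquad k\geq0,\quad n_j\geq1,\quad g_j\in\G,\quad g_1,\dots,g_{k-1}\neq1 .$$
By freeness, the words form an orthonormal basis of $L^2(M)$. Their linear span $M_0$ is the algebraic free product of $\C\G$ and $\C[S]$. The \emph{degree} of $\omega$ is $\sum n_j$, its \emph{label} is $g_0g_1\cdots g_k$, and its \emph{weight} is $k+\sum|g_j|$.

We need a standard form of Haagerup's inequality \cite{Haa,RX}, whose proof we recall.

\begin{fact}\label{fact_haagerup}
For each $d$ there is a constant $C_d$ such that $\|x\|\leq C_d\|x\|_2$ whenever $x$ is a linear combination of words of degree at most $d$ having the same label.
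\end{fact}

\begin{proof}
We may assume that the label is $1$, and that $k\geq1$ and $(n_1,\dots,n_k)$ are fixed. The elements $S_h=hSh\m$ are free, and $x$ is a combination of products $e_{n_1}(S_{h_1})\cdots e_{n_k}(S_{h_k})$ with $h_j\neq h_{j+1}$. On the free product Hilbert space, each factor is the sum of a creation, a diagonal and an annihilation operator. Since $h_j\ne h_{j+1}$, only $2k+1$ patterns survive in the product: creations, then at most one diagonal operator, then annihilations. Distinct strings of creations in a given pattern are contractions with orthogonal ranges. Diagonal operators with distinct indices $h$ act on orthogonal subspaces. So each pattern contributes at most $\max_j\|e_{n_j}\|\,\|x\|_2$ to the norm of $x$.
\end{proof}

For a real vector $\xi\in\ell^2(\G)$, put
$$\sigma(\xi)=\sum_{h\in\G}\xi(h)\,hSh\m .$$
By Fact \ref{fact_haagerup}, the series converges in norm to a self-adjoint element of $M$. One has $\|\sigma(\xi)\|_2\leq2\|\xi\|_2$, $\sigma(1)=S$ and $g\sigma(\xi)g\m=\sigma(g\xi)$. By the cocycle identity, the formulas
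$$\Delta(g)=\sigma(c(g))\,g\quad(g\in\G),\qquad\Delta(S)=0$$
define a derivation $\Delta\colon M_0\to M$, which satisfies $\Delta(x^*)=-\Delta(x)^*$.

Let us compute $\Delta(\omega)$. It is the sum, over $0\leq j\leq k$ and $h\in\G$, of the products obtained by replacing $g_j$ by $c(g_j)(h)\,hS(h\m g_j)$. Such a product is a multiple of a word, unless $h=1$ and $j\geq1$, or $h=g_j$ and $j\leq k-1$. Let $\Delta_j^+(\omega)$ be the sum of the non-exceptional terms with a given $j$, and let $\Delta^+=\sum_j\Delta_j^+$.

The exceptional terms multiply a letter $e_{n_j}$ by $S$, on the left or on the right. Since $S$ commutes with $e_{n_j}$, the two terms at this letter add up, with coefficient
$$\kappa_j=c(g_{j-1})(g_{j-1})+c(g_j)(1)=c(g_{j-1}g_j)(g_{j-1}).$$
Let $\Delta^0(\omega)$ be the sum over $j$ of the products where $e_{n_j}$ is replaced by $\kappa_j(Se_{n_j}-\tau(Se_{n_j}))$. Let $\Delta^-(\omega)$ be the sum of those where it is replaced by the scalar $\kappa_j\tau(Se_{n_j})$. Then $\Delta=\Delta^++\Delta^0+\Delta^-$.

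\begin{lem}\label{lem_symmetric}
On $M_0\subset L^2(M)$, the operator $\Delta^0$ is symmetric, and $\Delta^-$ is the formal adjoint of $\Delta^+$. Hence $\Delta$ is symmetric.
\end{lem}

\begin{proof}
The operator $\Delta^0$ preserves $(g_0,\dots,g_k)$. Its $j$th term acts on the letter $e_{n_j}$ by a real multiple of the compression of $S$ to the orthogonal complement of the constants. So it is symmetric.

The $j$th term of $\Delta^-(\omega)$ vanishes unless $n_j=1$. It also vanishes if $g_{j-1}g_j=1$, because $c(1)=0$. In the remaining cases, it is a multiple of the word obtained by replacing $g_{j-1}e_1g_j$ by $g_{j-1}g_j$, with coefficient $\|S\|_2\,c(g_{j-1}g_j)(g_{j-1})$. This is exactly the coefficient of the inverse replacement in $\Delta^+$.
\end{proof}

\subsection{Analytic vectors}

In what follows, $C$ denotes constants depending only on $c$. For $g,h\in\G$, put $\operatorname{ex}(g,h)=|h|+|h\m g|-|g|\geq0$.

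\begin{lem}\label{lem_geodesic}
There exists $r_0\in(0,1]$ such that for all $g\in\G$,
$$\sup_h|c(g)(h)|\leq C\qquad\text{and}\qquad\sum_hc(g)(h)^2e^{2r_0\operatorname{ex}(g,h)}\leq C|g| .$$
\end{lem}

\begin{proof}
Take $\rho\in(0,1]$ with $\nu_\rho(c(s))<\infty$ for all generators $s$, and put $r_0=\rho/4$. Write $g=s_1\cdots s_n$ with $n=|g|$, and put $p_i=s_1\cdots s_{i-1}$. Then $c(g)(h)=\sum_ic(s_i)(p_i\m h)$. Fix $h$ and put $d_i=|p_i\m h|$. The points $p_i$ lie on a geodesic from $1$ to $g$. Therefore $\operatorname{ex}(g,h)\leq2d_i$ for each $i$, and at most $2d+1$ indices satisfy $d_i\leq d$. In particular $\sum_ie^{-\rho d_i}\leq C$. Together with \eqref{eq_decay}, this gives the first bound. By Cauchy--Schwarz,
$$c(g)(h)^2e^{2r_0\operatorname{ex}(g,h)}\leq\Big(\sum_i|c(s_i)(p_i\m h)|\,e^{\rho d_i/2}\Big)^2\leq C\sum_ic(s_i)(p_i\m h)^2e^{2\rho d_i}.$$
Summing over $h$ and using \eqref{eq_decay} gives the second bound.
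\end{proof}

Let $N$ be the self-adjoint operator on $L^2(M)$ which multiplies each word by its weight. For $r\geq0$, let $E_r$ be the domain of $e^{rN}$, with the norm $\|x\|_{(r)}=\|e^{rN}x\|_2$. The space $M_0$ is dense in each $E_r$.

\begin{lem}\label{lem_scale}
For $0\leq r'<r\leq r_0$ and $x\in M_0$, one has $\|\Delta x\|_{(r')}\leq\dfrac{C}{r-r'}\|x\|_{(r)}$.
\end{lem}

\begin{proof}
We first bound $\Delta^+$. Let $|s|\leq r_0$, and let $x=\sum x_\omega\omega$ be a combination of words with the same $k$. For fixed $j$, the operator $\Delta_j^+$ sends distinct words to orthogonal vectors, since $\omega$ can be recovered from any word occurring in $\Delta_j^+(\omega)$. The term indexed by $h$ increases the weight by $1+\operatorname{ex}(g_j,h)$. By Lemma \ref{lem_geodesic},
$$\|e^{sN}\Delta_j^+e^{-sN}x\|_2^2\leq C\sum_\omega|x_\omega|^2\,|g_j(\omega)| .$$
Summing over $j$ with Cauchy--Schwarz, we get
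$$\|e^{sN}\Delta^+e^{-sN}x\|_2^2\leq C(k+1)\sum_\omega|x_\omega|^2\sum_j|g_j(\omega)|\leq C\|(N+1)x\|_2^2 .$$
Different values of $k$ have orthogonal images. So the operators $T_s=e^{sN}\Delta^+e^{-sN}(N+1)\m$ are uniformly bounded for $|s|\leq r_0$.

The operator $W=(N+1)e^{-(r-r')N}$ has norm at most $C/(r-r')$. On $M_0$ we have
$$e^{r'N}\Delta^+=T_{r'}We^{rN}\qquad\text{and}\qquad e^{r'N}\Delta^-=WT_{-r}^*e^{rN},$$
the second equality coming from Lemma \ref{lem_symmetric}. This gives the required bound for $\Delta^+$ and $\Delta^-$. Finally, $\Delta^0$ commutes with $N$, and $\|\Delta^0x\|_2\leq C\|Nx\|_2$ because the coefficients $\kappa_j$ are bounded by Lemma \ref{lem_geodesic}.
\end{proof}

\subsection{The flow acts by automorphisms}

\begin{proof}[Proof of Theorem \ref{thm_flow}]
By Lemmas \ref{lem_symmetric} and \ref{lem_scale}, $\Delta$ extends by continuity to a symmetric operator from $E=\bigcup_{r>0}E_r$ to itself. For $0<r\le r_0$, apply Lemma \ref{lem_scale} $n$ times with steps $r/n$. This gives
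$$\|\Delta^nx\|_2\leq(Cn/r)^n\|x\|_{(r)}\leq n!\,(Ce/r)^n\|x\|_{(r)} .$$
So every vector of $E$ is analytic. By Nelson's theorem \cite{Nel}, a symmetric operator with a dense set of analytic vectors is essentially self-adjoint. Let $\bar\Delta$ be the closure of $\Delta$, and let $U_t=e^{it\bar\Delta}$. Since $M_0\subset E_{r_0}$, there is $t_0>0$ such that
\begin{equation}\label{eq_series}
U_tx=\sum_n\frac{(it)^n}{n!}\Delta^nx\qquad\text{for all }x\in M_0\text{ and }|t|<t_0,
\end{equation}
the series being absolutely convergent in $L^2(M)$.

We check that $U_t$ is multiplicative. Let $\mathcal D$ be the span of the vectors of $E$ which involve only words of bounded degree with a single label. Then $M_0\subset\mathcal D$, and $\mathcal D\subset M$ by Fact \ref{fact_haagerup}. Since $\Delta$ preserves labels and raises degrees by at most one, $\Delta\mathcal D\subset\mathcal D$. For $x\in\mathcal D$, let $x_n\in M_0$ be the part of $x$ of weight at most $n$. Then $x_n\to x$ in some $E_r$ with $r>0$. So $x_n\to x$ and $\Delta x_n\to\Delta x$ in $L^2(M)$, and hence in operator norm by Fact \ref{fact_haagerup}. It follows that for $x,y\in\mathcal D$, the product $xy$ lies in the domain of $\bar\Delta$, and $\bar\Delta(xy)=\Delta(x)y+x\Delta(y)$. By induction,
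$$\bar\Delta^n(xy)=\sum_k\binom nk\Delta^k(x)\Delta^{n-k}(y).$$
Multiplication is continuous from $L^2(M)\times L^2(M)$ to $L^1(M)$. So \eqref{eq_series} gives $U_t(xy)=U_t(x)U_t(y)$ in $L^1(M)$, for $x,y\in M_0$ and $|t|<t_0$.

The involution permutes the words and preserves weights, so it commutes with $i\Delta$ on $E$. Thus $U_t(x^*)=U_t(x)^*$. Moreover $U_t(1)=1$ and $U_t(S)=S$. For $g\in\G$ we get $U_t(g)^*U_t(g)=1$, so $U_t(g)$ is a unitary of $M$. Hence $U_t$ restricts to a $*$--homomorphism $M_0\to M$, which preserves the trace because $U_t$ is unitary and fixes $1$. It extends to an embedding $\alpha_t\colon M\to M$ which agrees with $U_t$. This embedding is onto since $U_t$ is. By the group law, $U_t$ restricts to an automorphism $\alpha_t$ of $M$ for every $t\in\R$.

Let $g\in\G$. Since $\alpha_t(S)=S=\sigma(1)$, we have in $L^2(M)$
$$\frac d{dt}\alpha_t(g)=i\alpha_t\big(\sigma(c(g))g\big),\qquad\frac d{dt}\big(e^{-itS}\alpha_t(g)\big)=ie^{-itS}\alpha_t\big(\sigma(c(g)-1)g\big).$$
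These vectors have norm at most $2\|c(g)\|_2$ and $2\|c(g)-1\|_2$ respectively. Integrating over $[0,1]$ shows that $\alpha=\alpha_1$ is as required.
\end{proof}

\section{Obtaining decaying cocycles}\label{sec_cocycles}

\begin{thm}\label{thm_cocycles}
Let $\G\in\cC$, and let $\cP\subset\G\setminus\{1\}$ be finite.
\begin{enumerate}
\item[(a)] Assume that $w\neq1$ generates its centralizer and is equivalent to no element of $\cP$. Then there is $c\in Z(\G,\cP)$ with $c(w)=1$.
\item[(b)] If $g,h\in\G$ do not commute, then some $c\in Z(\G,\cP)$ is $\|\cdot\|_2$--unbounded on $\grp{g,h}$.
\item[(c)] If $\G$ is not abelian, there exist $u,v\in\G$ generating a free group of rank $2$ with the following property. For every $\eps>0$, some $c\in Z(\G,\cP)$ satisfies $c(u)=0$ and $\|c(v)-1\|_2<\eps$.
\end{enumerate}
\end{thm}

Assertion (a) will undo the cyclic splittings, and (c) will absorb free generators. Assertion (b) feeds the induction.

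In (a), it is enough to obtain $c(w)\in1+(1-w)\cA$, since one can subtract a coboundary. One may also replace $w$ by a conjugate, because
\begin{equation}\label{eq_conj}
c(gwg\m)=gc(w)+(1-gwg\m)c(g)
\end{equation}
and $c$ can be multiplied on the right by $g\m$.

We prove the theorem for $\G\in\cC_d$ by induction on $d$. If $\G$ is abelian, (b) and (c) are empty, and (a) only concerns $\G=\grp w$ and $\cP=\emptyset$, where it is clear. For the rest of this section, $\G$ splits as in Lemma \ref{lem_forms}, with Bass--Serre tree $T$, and the theorem holds for the vertex groups. We write $\cA=\cA(\G)$, and we put $t=1$ in case (2).

\subsection{Gluing cocycles}

Let $K$ be the disjoint union of the one or two vertex groups. A \emph{cocycle on $K$} is an $\cA$--valued cocycle on each vertex group. Two elements are \emph{equivalent in $K$} if they lie in the same vertex group and are equivalent there. In cases (2) and (3), $\gamma$ and $\gamma'$ are not equivalent in $K$.

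\begin{lem}\label{lem_glue}
Let $c$ be a cocycle on $K$. In cases (2) and (3), assume that
\begin{equation}\label{eq_glue}
c(\gamma')-tc(\gamma)\in(1-\gamma')\cA .
\end{equation}
Then there is a decaying cocycle on $\G$ which agrees with $c$ on a chosen vertex group, and agrees with $c$ up to a coboundary on the other one, if any. Condition \eqref{eq_glue} holds if $c$ is inner on $\gamma$ and $\gamma'$.
\end{lem}

\begin{proof}
Case (1) is clear. Otherwise write $c(\gamma')-tc(\gamma)=(1-\gamma')\xi$. In case (2), modify $c$ on one vertex group by the coboundary of $\pm\xi$. In case (3), put $c(t)=\xi$; the relation is respected by \eqref{eq_conj}. The last assertion follows from $t(1-\gamma)=(1-\gamma')t$.
\end{proof}

From now on, $\cQ$ denotes an arbitrary finite set of non-trivial elliptic elements of $\G$. Conjugating its elements does not change $Z(\G,\cQ)$, so we regard $\cQ$ as a subset of $K$.

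\begin{lem}\label{lem_elliptic}
Let $w\in K\setminus\{1\}$ generate its centralizer in $\G$, and assume that it is equivalent in $\G$ to no element of $\cQ$. Then there is $c\in Z(\G,\cQ)$ with $c(w)\in1+(1-w)\cA$.
\end{lem}

\begin{proof}
In case (1), apply (a) in the vertex group of $w$, and extend by zero. In cases (2) and (3), an element equivalent to $\gamma$ in $K$ is conjugate in $\G$ to a power of $\gamma'$. So we may assume that no element of $\cQ\cup\{w\}$ is equivalent to $\gamma$ in $K$. By induction, there are cocycles $c_0$ and $c_1$ on $K$ such that
\begin{itemize}
\item $c_0(w)=1$, and $c_0$ is inner on $\cQ\cup\{\gamma\}$;
\item $c_1(\gamma)=1$, and $c_1$ is inner on $\cQ\cup\{w,\gamma'\}$.
\end{itemize}
Put $c=c_0+c_1\cdot\big(t\m c_0(\gamma')\big)$. It is inner on $\cQ$, and $c(w)\in1+(1-w)\cA$. Both $c(\gamma')$ and $tc(\gamma)$ are congruent to $c_0(\gamma')$ modulo $(1-\gamma')\cA$, so Lemma \ref{lem_glue} applies.
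\end{proof}

\subsection{Hyperbolic elements}

Gluing gives no direct control on hyperbolic elements. We first find cocycles which grow along them, and then turn this growth into the invertibility of a matrix over $\cA$.

\begin{lem}\label{lem_growth}
For every hyperbolic element $w$, there is $c\in Z(\G,\cQ)$ such that $\liminf_{n\to\infty}\|c(w^n)\|_2^2/n>0$.
\end{lem}

\begin{proof}
By \eqref{eq_conj}, we may conjugate $w$. In case (1), write $w=a_1b_1\cdots a_kb_k$ in reduced form. Take $c=0$ on $A$, and $c(b)=1-b$ for $b\in B$. Then $\|c(w^n)\|_2^2=2kn$.

Consider cases (2) and (3). By Fact \ref{fact_tree}(i), we may assume that the axis of $w$ contains two consecutive edges $e,e'$ which meet at the vertex $A$ and have non-commuting stabilizers. We order them in the direction of translation. By (b) for $A$, there is a cocycle $A\to\cA(A)$ which is unbounded on the group generated by these two stabilizers, and inner on the elements of $\cQ\cup\{\gamma,\gamma'\}\subset K$ lying in $A$. Extend it by zero to $K$. Lemma \ref{lem_glue} gives $c\in Z(\G,\cQ)$ which agrees with it on $A$.

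The stabilizer of each edge $f$ of $T$ has a unique fixed point $\xi_f\in\cA$, and $\xi_{gf}=g\star\xi_f$. By unboundedness, $\xi_e\neq\xi_{e'}$. If $f$ is incident to the vertex $A$, then $\xi_f\in\cA(A)$. So if two edges $f,f'$ meet at the vertex $gA$, then $\xi_f-\xi_{f'}$ is supported on the coset $gA$. In case (2), if they meet at a vertex $gB$, then $\xi_f=\xi_{f'}$ because $B$ has a fixed point. Thus the increments of $\xi_f$ along the axis of $w$ have disjoint supports, and
$$\|c(w^n)+(w^n-1)\xi_e\|_2^2=\|\xi_{w^ne}-\xi_e\|_2^2\geq n\|\xi_{e'}-\xi_e\|_2^2 .$$
The lemma follows since $(w^n-1)\xi_e$ is bounded.
\end{proof}

\begin{prop}[Interpolation]\label{prop_interpolation}
Let $w_1,\dots,w_m$ be pairwise inequivalent hyperbolic elements, each generating its centralizer. There exist $c_1,\dots,c_m\in Z(\G,\cQ)$ such that $c_j(w_i)\in\delta_{ij}+(1-w_i)\cA$ for all $i,j$.
\end{prop}

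\begin{proof}
Let $d_j\in Z(\G,\cQ)$ be given by Lemma \ref{lem_growth} for $w_j$. In $M_m(\cA)$, consider
$$J=\big(d_j(w_i)\big)_{i,j},\qquad R=\operatorname{diag}(1-w_i),\qquad Q=JJ^*+RR^* .$$
It is enough to prove that $Q$ is invertible on $\ell^2(\G)^m$. Indeed, $Q\m$ then lies in $M_m(\cA)$ by Lemma \ref{lem_inverse}. Since $J(J^*Q\m)=1-R(R^*Q\m)$, the cocycles $c_j=\sum_ld_l\cdot(J^*Q\m)_{lj}$ are as required.

If $Q$ is not invertible, there are unit vectors $\eta^n=(\eta_1^n,\dots,\eta_m^n)$ with $\|J^*\eta^n\|_2\to0$ and $\|w_i\eta_i^n-\eta_i^n\|_2\to0$ for each $i$. Passing to a subsequence, we assume that $\|\eta_i^n\|_2^2\to\mu_i$, with $\sum\mu_i=1$. We claim that for every $g\in\G$,
\begin{equation}\label{eq_limit}
\lim_n\grp{g\eta_j^n,\eta_i^n}=\begin{cases}\mu_i&\text{if $i=j$ and $g\in\grp{w_i}$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

The first case follows from almost invariance. For the second one we argue in the style of Powers \cite{Pow}. The elements $w_i$ and $gw_jg\m$ do not commute, by inequivalence and malnormality. So their axes $l$ and $l'$ have bounded intersection. Let $I\subset l$ be the projection of $l'$, and let $I'\subset l'$ be the projection of $l$. These are bounded segments, and a point whose projection to $l$ is not in $I$ projects to $l'$ inside $I'$. Fix a vertex $o$, and let $Y$ be the set of $h\in\G$ such that $ho$ projects to $l$ inside $I$. Then $Y$ has infinitely many disjoint translates under $\grp{w_i}$, and $\G\setminus Y$ has infinitely many disjoint translates under $\grp{gw_jg\m}$. By almost invariance, the restriction of $\eta_i^n$ to $Y$ and the restriction of $g\eta_j^n$ to $\G\setminus Y$ both tend to $0$ in norm. This proves \eqref{eq_limit}.

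Put $s_{i,n}=1+w_i+\dots+w_i^{n-1}$. The states $x\mapsto\frac1n\tau(s_{i,n}xs_{i,n}^*)$ of $C^*_r(\G)$ converge on $\G$ to the indicator function of $\grp{w_i}$. So they converge pointwise to a state $\psi_i$. Since $s_{i,n}d_i(w_i)=d_i(w_i^n)$,
$$\psi_i\big(d_i(w_i)d_i(w_i)^*\big)=\lim_n\|d_i(w_i^n)\|_2^2/n>0 .$$
By \eqref{eq_limit} and norm density, $\grp{x\eta_j^n,\eta_i^n}\to\delta_{ij}\mu_i\psi_i(x)$ for all $x\in C^*_r(\G)$. Applying this to the entries of $JJ^*$ gives
$$\lim_n\|J^*\eta^n\|_2^2=\sum_{i,l}\mu_i\,\psi_i\big(d_l(w_i)d_l(w_i)^*\big)>0,$$
a contradiction.
\end{proof}

\subsection{End of the induction}

\begin{proof}[Proof of Theorem \ref{thm_cocycles}]
Replacing elements by equivalent ones, we may assume that $\cP=\cP_0\cup\{w_1,\dots,w_m\}$, where $\cP_0\subset K$ and the $w_i$ are as in Proposition \ref{prop_interpolation}. Let $c_1,\dots,c_m$ be given by that proposition for a set $\cQ\supset\cP_0$. For $c\in Z(\G,\cP_0)$ and $b_1,\dots,b_m\in\R\G$, define the \emph{correction}
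$$c'=c-\sum_jc_j\cdot r_j,\qquad\text{where }r_j=c(w_j)-(1-w_j)b_j .$$
It is inner on each $w_i$, so $c'\in Z(\G,\cP)$. Moreover $\|c'(g)-c(g)\|_2\leq\sum_j\|c_j(g)\|\,\|r_j\|_2$. Since $1-w_j$ has dense range, the norms $\|r_j\|_2$ can be made arbitrarily small. Thus $c$ is a pointwise $\|\cdot\|_2$--limit of its corrections.

(a) If $w$ is hyperbolic, apply Proposition \ref{prop_interpolation} to $w,w_1,\dots,w_m$. If $w$ is elliptic, we may assume that $w\in K$. Take $c\in Z(\G,\cP_0)$ from Lemma \ref{lem_elliptic}, and correct it using $\cQ=\cP_0\cup\{w\}$. This does not change $c(w)$ modulo $(1-w)\cA$.

(b) Let $H=\grp{g,h}$. Some $c\in Z(\G,\cP_0)$ is unbounded on $H$. Indeed, if $H$ contains a hyperbolic element, this is Lemma \ref{lem_growth}. Otherwise, after conjugation, $H$ lies in a vertex group. Apply (b) there, asking the cocycle to be inner on the elements of $\cP_0\cup\{\gamma,\gamma'\}$ lying in this vertex group, and use Lemma \ref{lem_glue}.

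The group $H$ is non-amenable by Fact \ref{fact_tree}. So there is $\kappa$ such that $\|\xi\|_2\leq\kappa(\|(1-g)\xi\|_2+\|(1-h)\xi\|_2)$ for all $\xi\in\ell^2(\G)$. If a cocycle $c'$ is bounded on $H$, then $H$ fixes a point of $\ell^2(\G)$ for the associated affine action, and therefore
$$\sup_{k\in H}\|c'(k)\|_2\leq2\kappa\big(\|c'(g)\|_2+\|c'(h)\|_2\big).$$
This inequality passes to pointwise limits. Hence some correction of $c$ is unbounded on $H$.

(c) We first find $u,v$ and the cocycles with $\cP_0$ in place of $\cP$. In case (1), take non-trivial elements $u\in A$ and $v\in B$. Let $c$ vanish on $A$ and be the coboundary of $\xi\in\R\G$ on $B$; then $c(v)=(1-v)\xi$ can be arbitrarily close to $1$. In cases (2) and (3), apply (c) to the non-abelian group $A$, asking the cocycles to be inner on the elements of $\cP_0\cup\{\gamma,\gamma'\}$ lying in $A$, and use Lemma \ref{lem_glue}.

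Now correct these cocycles using $\cQ=\cP_0\cup\{u\}$. After subtracting coboundaries from the $c_j$, we have $c_j(u)=0$. The corrections then still vanish on $u$, and their values at $v$ approximate $1$.
\end{proof}

\section{Absorbing a free generator}\label{sec_absorb}

\begin{prop}\label{prop_absorb}
Let $\G\in\cC$ be non-abelian, and let $P$ be a non-trivial abelian subgroup. There is an isomorphism $L(\G)\to L(\G*\Z)$ which is the identity on $P$.
\end{prop}

Given Theorems \ref{thm_flow} and \ref{thm_cocycles}, we can follow the scheme used for free groups in \cite{OAI}. One needs cocycles which are small on the generators and close to $1$ on some long element.

\subsection{Small cocycles}

\begin{lem}\label{lem_moments}
In the free group with basis $(u,v)$, and for $n\geq2$, put
$$w_k=u^{n}v\,u^{n^2}v\cdots u^{n^k}v\quad(0\leq k\leq n),\qquad Y_n=w_1+\dots+w_n .$$
Then $\|Y_n\|\leq5\sqrt n$. Moreover, the moments of $Y_nY_n^*/n$ converge to those of a probability measure $\mu$ on $[0,4]$ with no atom at $0$.
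\end{lem}

\begin{proof}
Let $0=k_0<k_1<\dots<k_r\leq n$ with $k_j-k_{j-1}\geq2$. The elements $w_{k_{j-1}}\m w_{k_j}$ are positive words containing at least two letters $v$, and all their exponents of $u$ are distinct. In a reduced product of these elements and their inverses, the only letter $v$ of such a word which can cancel is its last one. So they form a free family, and so do $w_{k_1},\dots,w_{k_r}$. A sum of $r$ elements of a free family has norm at most $2\sqrt r$ \cite{Haa}. Separating $w_1$, the even indices and the other odd indices gives $\|Y_n\|\leq1+4\sqrt n$.

Fix $m$, and let $n>m$. The number $\tau((Y_nY_n^*)^m)$ counts the tuples such that $w_{i_1}w_{j_1}\m\cdots w_{i_m}w_{j_m}\m=1$. The exponent sum of $u$ in this product is $\sum_la_ln^l$, where
$$a_l=\#\{s:i_s\geq l\}-\#\{s:j_s\geq l\}.$$
As $|a_l|<n$, it vanishes only if all $a_l$ do, that is, if $(j_s)$ is a permutation of $(i_s)$. Apart from $O(n^{m-1})$ such tuples, the indices $i_s$ are distinct, pairwise non-consecutive, and different from $1$. The $w_{i_s}$ then form a free family, and the product is trivial exactly when the pairing of equal indices is non-crossing. So $\tau((Y_nY_n^*/n)^m)$ tends to the $m$th Catalan number. This is the $m$th moment of the measure $\frac1{2\pi}\sqrt{(4-x)/x}\,dx$ on $[0,4]$.
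\end{proof}

\begin{lem}\label{lem_small}
Let $\G$ and $P$ be as in Proposition \ref{prop_absorb}. For every $\eps>0$, there exist $w\in\G$ and a decaying cocycle $c$ vanishing on $P$, such that $\|c(w)-1\|_2<\eps$, and $\|c(s)\|_2<\eps$ for every generator $s$.
\end{lem}

\begin{proof}
Since $\mu$ has no atom at $0$, there is a real polynomial $f$ such that $\int(1-xf(x))^2d\mu<\eps^2/9$. Put $b=1+\sup_{[0,25]}|f|$. Choose $p\in P\setminus\{1\}$, apply Theorem \ref{thm_cocycles}(c) with $\cP=\{p\}$, and multiply the resulting cocycle on the right by $v$. We get $c_0\in Z(\G,\{p\})$ such that
$$c_0(u)=0,\qquad c_0(v)=vy,\qquad\|y-1\|_2<\eps/(75b).$$
Let $\xi\in\cA$ be the fixed point of $p$. It is fixed by $P$, so $c_1(g)=c_0(g)-(1-g)\xi$ vanishes on $P$.

With the notation of Lemma \ref{lem_moments}, we have $c_0(w_k)=c_0(w_{k-1})+w_ky$, so $c_0(w_n)=Y_ny$. Put
$$a_n=\tfrac1nY_n^*f(Y_nY_n^*/n)\in\R\G .$$
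Then $\|a_n\|\leq5b/\sqrt n$, and $\|Y_na_n-1\|_2<\eps/3$ for $n$ large. The cocycle $c=c_1a_n$ vanishes on $P$, and its values on the generators tend to $0$ as $n\to\infty$. Finally,
$$\|c(w_n)-1\|_2\leq\|Y_n\|\,\|y-1\|_2\,\|a_n\|+\|Y_na_n-1\|_2+2\|\xi\|_2\|a_n\|,$$
which is less than $\eps$ for $n$ large.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Proposition \ref{prop_absorb}]
Let $M=L(\G*\grp z)$. We claim the following. Given a finite set $F\subset\C\G$, an element $y\in M$ and $\delta>0$, there exist $x\in\C\G$ and an automorphism $\theta$ of $M$ fixing $P$ pointwise, such that
$$\|\theta(f)-f\|_2<\delta\ \text{ for all }f\in F,\qquad\|\theta(x)-y\|_2<\delta .$$

Choose $y'\in\C[\G*\grp z]$ with $\|y-y'\|_2<\delta/2$. For $\eps>0$, take $w$ and $c$ from Lemma \ref{lem_small}, and $\alpha$ from Theorem \ref{thm_flow}. Let $\beta$ be induced by the automorphism of $\G*\grp z$ which fixes $\G$ and sends $z$ to $zw\m$. Then $\theta=\beta\alpha$ fixes $P$, and
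$$\|\theta(s)-s\|_2<2\eps\ \text{ for each generator $s$ of $\G$},\qquad\|\theta(w)-z\|_2<2\eps .$$
Let $x\in\C\G$ be obtained by substituting $w$ for $z$ in $y'$. Products of unitaries are $1$--Lipschitz in each factor for $\|\cdot\|_2$. So $\|\theta(x)-y'\|_2$ and the $\|\theta(f)-f\|_2$ are at most $C\eps$, where $C$ depends only on $y'$ and $F$. The claim follows by taking $\eps$ small.

Enumerate $\G=\{g_1,g_2,\dots\}$, and choose a sequence $(y_k)$ in $M$ all of whose tails are $\|\cdot\|_2$--dense. Put $\Theta_0=\mathrm{id}$. Inductively, let $x_k$ and $\theta_k$ be given by the claim for
$$F=\{g_1,\dots,g_k,x_1,\dots,x_{k-1}\},\qquad y=\Theta_{k-1}\m(y_k),\qquad\delta=2^{-k},$$
and put $\Theta_k=\Theta_{k-1}\theta_k$. For each $g\in\G$, the sequence $\Theta_k(g)$ is $\|\cdot\|_2$--Cauchy, so it converges to a unitary $\Theta(g)\in M$. The map $\Theta$ is a homomorphism, it is the identity on $P$, and $\tau(\Theta(g))=\tau(g)$. Hence it extends to an embedding $L(\G)\to M$. By construction,
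$$\|\Theta(x_k)-y_k\|_2\leq\|\Theta_k(x_k)-y_k\|_2+\sum_{j>k}\|\theta_j(x_k)-x_k\|_2\leq2^{1-k}.$$
So the image of $\Theta$ is $\|\cdot\|_2$--dense, and $\Theta$ is onto.
\end{proof}

\section{Isomorphism theorem and corollaries}\label{sec_main}

\begin{thm}[Isomorphism theorem, simple version]\label{thm_simple}
Let $\G$ be a finitely generated non-abelian group acting freely on an $\R^n$--tree, for instance a non-abelian limit group. Then $L(\G)\cong L(F_2)$.
\end{thm}

Since $L(\Z^r*\Z)\cong L(F_2)$ for $r\geq1$, this follows from Proposition \ref{prop_class} and the next statement.

\begin{thm}[Isomorphism theorem, detailed version]\label{thm_detailed}
Let $\G\in\cC$ be non-abelian, and let $P$ be a maximal abelian subgroup of $\G$. There is an isomorphism $L(\G)\to L(P*\Z)$ which is the identity on $P$.
\end{thm}

We first undo one cyclic splitting.

\begin{lem}\label{lem_cut}
Let $\G$ be as in case (2) or (3) of Lemma \ref{lem_forms}. Put $\G'=A*B$ in case (2), and $\G'=A*\Z$ in case (3). Then $L(\G*F_3)\cong L(\G'*F_2)$. Given a non-cyclic abelian subgroup $P$ of a vertex group, the isomorphism can be chosen to be the identity on $P$.
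\end{lem}

\begin{proof}
If $P\subset A$, its non-trivial elements are not equivalent to $\gamma$ in $A$, since the centralizer of $\gamma$ in $A$ is cyclic. So Theorem \ref{thm_cocycles}(a) gives a decaying cocycle $c$ on $A$ with $c(\gamma)=1$, such that $\gamma'$ fixes a point $\xi_1$ in case (3), and $P$ fixes a point $\xi_2$ if $P\subset A$. Put $\xi_i=0$ when it is not defined in this way. Extend $c$ to $A*\grp{y_1}*\grp{y_2}$ by $c(y_i)=-y_i\xi_i$, so that $y_i\star\xi_i=0$. Then $c$ vanishes on $y_1\gamma'y_1\m$ in case (3), and on $y_2Py_2\m$ if $P\subset A$.

Let $G=A*\grp{y_1}*\grp{y_2}*\grp z$. By Theorem \ref{thm_flow}, there is an automorphism $\alpha$ of $L(G)$ which fixes these elements and sends $\gamma$ to $z\gamma$.

In case (2), we have $\G*F_3=G*_{\gamma=\gamma'}B$. By Fact \ref{fact_amalgam}, its von Neumann algebra is isomorphic to that of
$$G*_{z\gamma=\gamma'}B=A*B*\grp{y_1}*\grp{y_2}.$$

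In case (3), let $G'$ be free with basis $(x,s)$, and let $H=\grp{x,sxs\m}$. Embed $H$ in $G$ by $j(x)=\gamma$ and $j(sxs\m)=y_1\gamma'y_1\m$. Then $G*_jG'=\G*F_3$, the stable letter being $t=y_1\m s$. The embedding $j'=\alpha j$ is given by $j'(x)=z\gamma$ and $j'(sxs\m)=y_1\gamma'y_1\m$. By Fact \ref{fact_amalgam}, $L(\G*F_3)$ is isomorphic to the von Neumann algebra of
$$G*_{j'}G'=\grp{G,s\mid sz\gamma s\m=y_1\gamma'y_1\m}=A*\grp s*\grp{y_1}*\grp{y_2}.$$

If $P\subset B$ in case (2), the isomorphism is the identity on $P$. If $P\subset A$, it is the identity on $y_2Py_2\m$. On $P$ it is then the conjugation by a unitary, which we remove by composing with an inner automorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_detailed}]
Say that a pair $P\subset\G$ is \emph{stably standard} if, for some $k$ and $l$, there is an isomorphism $L(\G*F_k)\to L(P*F_l)$ which is the identity on $P$. This only depends on the conjugacy class of $P$.

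We first show that for any $\G\in\cC_d$, the pair $P\subset\G$ is stably standard if $P$ is trivial, or maximal abelian and non-cyclic. For $d=0$, either $P=\G$, or $P$ is trivial and we use $L(\Z^r)\cong L(\Z)$. For the induction step, split $\G$ as in Lemma \ref{lem_forms}. By Fact \ref{fact_tree}(iii), we may assume that $P$ lies in a vertex group, where it is again trivial or maximal abelian. By Lemma \ref{lem_cut}, we may replace $\G$ by the free product of its vertex groups. Now apply the induction hypothesis to $P$ in its vertex group, and to the trivial subgroup of the other vertex group, if any. The free product of the two isomorphisms is as required.

Next, let $P=\grp w$ be an infinite cyclic maximal abelian subgroup. By Theorem \ref{thm_cocycles}(a) and Theorem \ref{thm_flow}, some automorphism of $L(\G*\grp z)$ sends $w$ to $zw$. Composing with $z\mapsto zw\m$, we get one which sends $w$ to $z$. By the previous paragraph, $L(\G*F_k)\cong L(F_l)$ for some $k,l$. So there is an isomorphism $L(\G*\grp z*F_k)\to L(\grp z*F_l)$ sending $w$ to $z$, and $P\subset\G$ is stably standard.

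Thus for every maximal abelian subgroup $P$, we have an isomorphism $L(\G*F_k)\to L(P*F_l)$ which is the identity on $P$. Adding a free generator on both sides, we may assume that $l\geq1$. Since $P$ is finitely generated, the groups $\G*F_j$ for $j\geq0$ and $P*F_j$ for $j\geq1$ are non-abelian members of $\cC$. Repeated use of Proposition \ref{prop_absorb} gives isomorphisms
$$L(\G)\cong L(\G*F_k)\cong L(P*F_l)\cong L(P*\Z),$$
all of which are the identity on $P$.
\end{proof}

\begin{cor}\label{cor_words}
Let $k\geq2$, and let $w\in F_k$ be a non-trivial element which is not a proper power. Some automorphism of $L(F_k)$ sends $w$ to a basis element of $F_k$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm_detailed} to $\grp w$ and to the group generated by a basis element. Compose the first isomorphism with the inverse of the second.
\end{proof}

Finally, the detailed version computes amalgams with arbitrary groups. The following is a von Neumann algebraic counterpart of a theorem of Gaboriau \cite{Gab} on amalgams along the boundary of a surface.

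\begin{cor}
Let $\G\in\cC$ be non-abelian, let $P$ be a maximal abelian subgroup of $\G$, and let $G$ be any countable group containing a copy of $P$. There is an isomorphism $L(G*_P\G)\to L(G*\Z)$ which is the identity on $G$.
\end{cor}

\begin{proof}
By Theorem \ref{thm_detailed}, $L(G)*_{L(P)}L(\G)\cong L(G)*_{L(P)}L(P*\Z)=L(G*\Z)$.
\end{proof}

\end{document}
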